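\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cd}{cd}

\title{The profinite homotopy type of Torelli space\\ and the secondary classes of the Johnson kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

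\begin{document}
\maketitle

\begin{abstract}
We prove that the Torelli group of a closed surface is good in the sense of Serre only in genus at most $2$. In every higher genus, some finite cover of Torelli space carries a mod $2$ cohomology class of positive degree that no further finite cover kills. The same holds for the Johnson kernel in genus at least $4$. We then show that Morita's secondary classes on the Johnson kernel are all nonzero in large genus, and that they generate an exterior algebra in a stable range.
\end{abstract}

\section*{Introduction}

Throughout, $S$ is a closed oriented surface and $g$ is its genus. The Torelli group $\I_g$ is the kernel of the map from the mapping class group $\MCG_g$ onto $\Sp=\Sp_{2g}(\Z)$. For $g\geq2$, the Torelli space $\Tor(S)$ is a classifying space for $\I_g$. With its homotopy type in view, Haettel \cite{Hae} compactified $\Tor(S)$ by means of the period map to the space of marked symplectic lattices. We study two ways in which the arithmetic of these lattices shows up in that homotopy type. We use the period map and its ramification locus, though not the compactification.

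The first concerns finite covers. Following Serre \cite[I, \S2.6]{Ser}, a group $\Gamma$ is \emph{good} if it has the same cohomology as its profinite completion $\widehat\Gamma$, for all finite coefficient modules. Equivalently, the profinite completion of the space $B\Gamma$ is still aspherical \cite[\S6]{AM}. Free groups, surface groups and braid groups are good. Whether $\MCG_g$ is good for $g\geq3$ is a well-known question going back to Grothendieck (see \cite{LS}). We answer the corresponding question for the Torelli group.

\begin{thA}
The Torelli group $\I_g$ is good if and only if $g\leq2$. For every $g\geq3$, there are a finite cover $Y$ of $\Tor(S)$ and a class of positive degree in $H^*(Y;\F_2)$ whose pullback to every finite cover of $Y$ is nonzero.
\end{thA}

Thus the profinite completion of Torelli space has a nonzero higher homotopy group when $g\geq3$. We obtain the same conclusion for every finitely generated normal subgroup of $\I_g$ with nilpotent quotient (Corollary~\ref{cor:kernel}). This includes the Johnson kernel $\K_g$, generated by the separating Dehn twists, when $g\geq4$.

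The group $\Sp$ is not good, because of the congruence subgroup property (see \cite{GJZ}). In degree two this goes back to Deligne \cite{Del}, and Hain \cite{Hai} found a related central discrepancy between completions of $\I_g$ and of $\MCG_g$. Such central discrepancies do not by themselves prevent $\I_g$ from being good. Our argument shows that, if $\I_g$ were good, a further part of the defect of $\Sp$ would persist on moduli space. Since $-1$ is central in $\Sp$, Smith theory would make this defect visible on the hyperelliptic locus. But that locus has a good fundamental group, and a theorem of Boggi \cite{Bog} shows that its finite covers are dominated by restrictions of covers of moduli space. Goodness has been used before to control finite subgroups and their centralizers, for instance in \cite{MZ}. I know of no earlier result on the goodness of $\I_g$ for $g\geq3$.

\bigskip

The second phenomenon is rational. The odd Miller--Morita--Mumford class $e_{2i-1}$ vanishes on $\K_g$ for two reasons. It is pulled back by the period map, and it is also a polynomial in the extended Johnson homomorphism \cite{KM}. Comparing the two, Morita \cite{Mo2,Mo3} defined \emph{secondary classes}
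\[ d_i\in H^{4i-3}(\K_g;\Q),\qquad i\geq1. \]
The class $d_1$ is the core of the Casson invariant, and is nonzero. Morita posed the problem of proving that all the others are nonzero \cite{Mo3}.

\begin{thB}
Let $k\geq1$ and $g\geq3k+2$. The products $d_{i_1}\cdots d_{i_s}$ of total degree $k$, with $i_1<\dots<i_s$, are linearly independent in $H^k(\K_g;\Q)$. In particular $d_i\neq0$ for $g\geq12i-7$.
\end{thB}

The closest earlier result is the solution of Morita's conjecture on the even classes $e_{2i}$ on the Torelli group, by Kupers and Randal-Williams \cite{KRW} and Gaifullin \cite{Gai}. Theorem B uses Gaifullin's finite generation theorem, and adapts his argument with Dehn twists to the Johnson kernel. It also borrows from \cite{KRW} the use of Borel's vanishing theorem, and from Dimca and Papadima \cite{DP} the use of symplectic symmetry on the character torus. Theorem A is independent of these works.

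We do not decide whether $\MCG_g$ is good, and we do not determine the degree of the class in Theorem A.

\bigskip

The first section gathers a few facts on the cohomology of finite covers. In the second we compare moduli space with the symplectic group, assuming that the Torelli group is good. In the third the hyperelliptic locus gives a contradiction, which proves Theorem A. We then study the homology of the Johnson kernel, and the last section proves Theorem B. Standard facts on mapping class groups can be found in \cite{FM}.

\section{A little cohomology of finite covers}

In Sections 1 to 3, cohomology has coefficients in $\F_2$ unless otherwise stated. For a group $\Gamma$, set
\[ \tH^n(\Gamma)=\varinjlim H^n(\Gamma'), \]
where $\Gamma'$ runs over the subgroups of finite index and the maps are restrictions. We say that $\Gamma$ is \emph{good at $2$} if $\tH^n(\Gamma)=0$ for all $n>0$. This property is invariant under commensurability.

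A good group is good at $2$. Free groups, surface groups, finitely generated virtually nilpotent groups, and iterated extensions of finitely generated free groups are good (see \cite[I, \S2.6]{Ser} and \cite{GJZ}).

\begin{lem}\label{lem:cd}
Suppose that $\Gamma$ is good at $2$ and has finite cohomological dimension. If $A$ is a closed subgroup of $\widehat\Gamma$, then $H^n(A)=0$ for $n>\cd\Gamma$, and $A$ has no element of order $2$.
\end{lem}

\begin{proof}
Let $M$ be a finite $2$-primary $\widehat\Gamma$-module. Take the direct limit, over the normal subgroups $\Gamma'$ of finite index, of the spectral sequences
\[ H^a(\Gamma/\Gamma';H^b(\Gamma';M))\Longrightarrow H^{a+b}(\Gamma;M). \]
The rows $b>0$ vanish in the limit, so $H^*(\widehat\Gamma;M)=H^*(\Gamma;M)$. Hence $\cd_2\widehat\Gamma\leq\cd\Gamma$. This bound passes to closed subgroups, and $\Z/2$ has infinite cohomological dimension.
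\end{proof}

\begin{lem}\label{lem:sp}
For $g\geq2$, the group $\tH^n(\Sp)$ is zero for large $n$, and nonzero for some $n>0$.
\end{lem}

\begin{proof}
The level $4$ subgroup of $\Sp$ has finite cohomological dimension, which gives the first claim. By the congruence subgroup property \cite{BMS}, its profinite completion contains $\Sp_{2g}(\Z_3)$, hence an element of order $2$. By Lemma~\ref{lem:cd}, it is not good at $2$.
\end{proof}

The next lemma needs no finiteness of the cohomology of $J$. This matters, since the total cohomology of the Torelli group is infinite-dimensional.

\begin{lem}\label{lem:inflation}
Let $J$ be a finitely generated normal subgroup of $\Gamma$. Suppose that $J$ is good at $2$ and that $\Gamma/J$ is of type $FP_\infty$. Then for every subgroup $L$ of finite index in $\Gamma$, inflation gives an isomorphism
\[ \varinjlim H^*(L/J')\longrightarrow H^*(L). \]
Here $J'$ runs over the subgroups of finite index in $J$ that are normal in $\Gamma$ and contained in $L$.
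\end{lem}

\begin{proof}
Since $J$ is finitely generated, the groups $J'$ are cofinal among the subgroups of finite index in $J$. Consider the spectral sequences
\[ H^a(L/J';H^b(J'))\Longrightarrow H^{a+b}(L). \]
The group $L/J'$ is of type $FP_\infty$. So each element of the left-hand side comes from a finitely generated $L$-submodule of $H^b(J')$. If $b>0$, the generators of this submodule vanish on some smaller $J''$. Restriction to $J''$ is $L$-equivariant, so the whole submodule vanishes there. Only the row $b=0$ remains in the direct limit.
\end{proof}

\section{Comparison with the symplectic group}\label{sec:comparison}

In this section and the next, $g\geq3$ and $S$ has one marked point. Let $G=\MCG_{g,1}$ be its mapping class group and $N=\I_{g,1}$ its Torelli group, so that $G/N=\Sp$. The group $N$ has finite cohomological dimension, and it is finitely generated by Johnson's theorem \cite{Joh}. The preimage $G[4]$ of the level $4$ subgroup of $\Sp$ is torsion-free. Fix a hyperelliptic involution $\iota\in G$ having the marked point as a fixed point. Its image in $\Sp$ is $-1$.

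Let $N'$ be a subgroup of finite index in $N$ that is normal in $G$. Denote by $A(N')$ the intersection of all subgroups of finite index in $G/N'$. Since $\Sp$ is residually finite, $A(N')$ lies in the finite group $N/N'$.

We call $(G',N')$ a \emph{central pair} if $G'$ is a normal subgroup of finite index in $G$, with $N'\subset G'\subset G[4]$, such that:
\begin{enumerate}
\item the kernel of $G'/N'\to\Sp$ is $A(N')$;
\item the group $G'/N'$ centralizes $\langle N,\iota\rangle/N'$ in $G/N'$.
\end{enumerate}
The group $\langle N,\iota\rangle/N'$ is finite and normal in $G/N'$, so its centralizer has finite index. Therefore, for fixed $N'$, both conditions hold for all sufficiently small $G'\supset N'$. It follows that central pairs form a directed set under reverse inclusion.

For a central pair, $G'/N'$ is a central extension of a subgroup $\Sp'$ of finite index in $\Sp$ by the finite abelian group $A(N')$. The subgroups $\Sp'$ so obtained are cofinal among those of finite index. Moreover, the subgroup of $G/N'$ generated by $G'$ and $\iota$ is the direct product
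\[ (G'/N')\times\langle\iota\rangle. \]

\begin{pro}\label{pro:survive}
Suppose that $N$ is good at $2$.
\begin{enumerate}
\item For every $N_0$, and every sufficiently small $N_1\subset N_0$, the elements of order $2$ in $A(N_1)$ have trivial image in $A(N_0)$.
\item There are a central pair $(G_0,N_0)$ and a class $x\in H^a(G_0/N_0)$, with $a>0$, whose pullback to $G'/N'$ is nonzero for every smaller central pair $(G',N')$.
\end{enumerate}
\end{pro}

\begin{proof}
The group $A=\varprojlim A(N')$ is a closed abelian subgroup of $\widehat N$. By Lemma~\ref{lem:cd} it has no element of order $2$. So the finite groups $\{c\in A(N'):c^2=1\}$ have trivial inverse limit, which gives the first claim.

By the same lemma, there is a largest $r\geq0$ with $H^r(A)\neq0$. By Lemma~\ref{lem:sp}, there is a largest $m$ with $\tH^m(\Sp)\neq0$, and $m>0$. Take the direct limit of the spectral sequences of the central extensions above. This gives
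\[ E_2^{a,b}=\tH^a(\Sp)\otimes H^b(A)\Longrightarrow\varinjlim H^{a+b}(G'/N'). \]
The corner term $E_2^{m,r}$ is nonzero and survives. So the limit on the right is nonzero in degree $m+r>0$.
\end{proof}

\section{The hyperelliptic locus and the proof of Theorem A}

We keep the notation of Section~\ref{sec:comparison}. All hyperelliptic involutions in $G$ are conjugate to $\iota$, since the hyperelliptic mapping class group permutes the Weierstrass points transitively. We write $C_\Gamma(\,\cdot\,)$ for centralizers in $\Gamma$.

Let $\mathcal H_g\subset\MCG_g$ be the centralizer of the image of $\iota$, and let $\mathcal H_{g,1}$ be its preimage in $G$. Boggi proved the congruence subgroup property for $\mathcal H_{g,1}$ \cite{Bog}. We use it in the following form: \emph{every subgroup of finite index in $\mathcal H_{g,1}$ contains $\mathcal H_{g,1}\cap G'$ for some normal subgroup $G'$ of finite index in $G$.}

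\begin{lem}\label{lem:hyp}
Let $G_0$ be a normal subgroup of finite index in $G$, and let $x\in H^a(G_0)$ with $a>0$. There is a normal subgroup $G_1\subset G_0$ of finite index in $G$ such that $x$ vanishes on $C_{G_1}(\iota')$ for every hyperelliptic involution $\iota'\in G$.
\end{lem}

\begin{proof}
The group $C=C_G(\iota)$ embeds in $\mathcal H_g$ as the stabilizer of a Weierstrass point. By the Birman--Hilden theorem, it is commensurable with the pure mapping class group of a sphere with $2g+2$ marked points. The latter is an iterated extension of finitely generated free groups, so $C$ is good at $2$.

Every subgroup $C'$ of finite index in $C$ is the intersection of $C$ with a subgroup of finite index in $\mathcal H_{g,1}$, namely the preimage of the image of $C'$ in $\mathcal H_g$. By Boggi's theorem, $C'$ contains $C\cap G'$ for some normal subgroup $G'$ of finite index in $G$. Both statements also hold for the conjugates of $\iota$.

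The hyperelliptic involutions form finitely many $G_0$-conjugacy classes, with representatives $\iota_1,\dots,\iota_s$. For each $j$, the class $x$ vanishes on a subgroup $C_j$ of finite index in $C_{G_0}(\iota_j)$. Choose $G_1\subset G_0$ normal of finite index in $G$, with $C_{G_1}(\iota_j)\subset C_j$ for all $j$. Since conjugation by $G_0$ fixes $x$ and preserves $G_1$, this subgroup has the required property.
\end{proof}

\begin{thm}\label{thm:marked}
For $g\geq3$, the group $\I_{g,1}$ is not good at $2$.
\end{thm}

\begin{proof}
Suppose that $N$ is good at $2$. Let $(G_0,N_0)$ and $x$ be given by Proposition~\ref{pro:survive}. Apply Lemma~\ref{lem:hyp} to the pullback of $x$ to $G_0$, obtaining $G_1$. Choose $N_1\subset N_0\cap G_1$ as in the first part of Proposition~\ref{pro:survive}. Then choose a central pair $(G_2,N_1)$ with $G_2\subset G_1$.

Set $L=G_2\rtimes\langle\iota\rangle$, and let
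\[ \varphi:L\longrightarrow(G_0/N_0)\times\langle\iota\rangle \]
be reduction modulo $N_0$. Let $t$ be the nonzero class in $H^1(\langle\iota\rangle)$, and put $u_n=\varphi^*(x\otimes t^n)$.

\medskip

We first show that $u_n$ vanishes on the centralizer of every element $\iota'\in L$ of order $2$. Since $G_2$ is torsion-free, $\iota'$ lies in the coset $G_2\iota$. Its image in $\Sp$ has finite order and is congruent to $-1$ modulo $4$, so it equals $-1$. Thus $\iota'$ is a hyperelliptic involution, and $\iota'=c\iota$ with $c\in G_2\cap N$.

As $(G_2,N_1)$ is a central pair, the image of $c$ in $G/N_1$ lies in $A(N_1)$ and commutes with $\iota$. Its square is therefore trivial. By the choice of $N_1$, the image of $c$ in $G/N_0$ is trivial. Hence $\varphi(\iota')=(1,\iota)$, and $\varphi$ restricts to a product map on
\[ C_L(\iota')=C_{G_2}(\iota')\times\langle\iota'\rangle. \]
The restriction of $u_n$ is then $x|_{C_{G_2}(\iota')}\otimes t^n$, which is zero by the choice of $G_1$.

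\medskip

The group $L$ has finite virtual cohomological dimension, and its finite subgroups have order at most $2$. So in large degrees the restriction map
\[ H^*(L)\longrightarrow\prod_{\iota'}H^*(C_L(\iota')) \]
is injective \cite[X.7]{Bro}. This is the localization theorem for the involution $\iota$ of the quotient of Teichm\"uller space by $G_2$. It follows that $u_n=0$ for some $n$.

\medskip

By Lemma~\ref{lem:inflation}, the pullback of $x\otimes t^n$ already vanishes on $L/N_2$ for some $N_2\subset N_1$. Choose a central pair $(G_3,N_2)$ with $G_3\subset G_2$. The group $L/N_2$ contains $(G_3/N_2)\times\langle\iota\rangle$, and on this subgroup our class is
\[ x|_{G_3/N_2}\otimes t^n. \]
This is nonzero by Proposition~\ref{pro:survive} and the K\"unneth formula, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
For $g\leq1$ the group $\I_g$ is trivial, and $\I_2$ is free \cite{Mes}. These groups are good.

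Let $g\geq3$, and consider the Birman sequence
\[ 1\longrightarrow\pi\longrightarrow\I_{g,1}\longrightarrow\I_g\longrightarrow1,\qquad\pi=\pi_1(S). \]
We claim that the groups $L\cap\pi$, for $L$ of finite index in $\I_{g,1}$, are cofinal among the subgroups of finite index in $\pi$. Indeed, let $\pi'$ be characteristic of finite index in $\pi$. The kernel of the action of $\I_{g,1}$ on $\pi/\pi'$ meets $\pi$ in the preimage of the centre of $\pi/\pi'$. Since $\widehat\pi$ has trivial centre \cite{And}, compactness shows that these preimages are cofinal.

The surface group $\pi$ is good, and the cohomology of each $L\cap\pi$ is finite. So the rows $b>0$ vanish in the direct limit of the spectral sequences
\[ H^a\bigl(L/(L\cap\pi);H^b(L\cap\pi)\bigr)\Longrightarrow H^{a+b}(L). \]
This gives $\tH^*(\I_g)\cong\tH^*(\I_{g,1})$. By Theorem~\ref{thm:marked}, $\tH^n(\I_g)\neq0$ for some $n>0$. Since $\Tor(S)$ is a classifying space for $\I_g$, this is the assertion on finite covers. In particular $\I_g$ is not good.
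\end{proof}

\begin{cor}\label{cor:kernel}
Let $g\geq3$, and let $J$ be a finitely generated normal subgroup of $\I_g$ with nilpotent quotient. Then $J$ is not good at $2$. In particular $\K_g$ is not good for $g\geq4$.
\end{cor}

\begin{proof}
Suppose that $J$ is good at $2$. By Lemma~\ref{lem:inflation}, every class on a subgroup $L$ of finite index in $\I_g$ is inflated from some $L/J'$. This quotient is finitely generated and virtually nilpotent, hence good. So $\I_g$ is good at $2$, contradicting Theorem A. The group $\K_g$ has abelian quotient in $\I_g$, and it is finitely generated for $g\geq4$ \cite{CEP}.
\end{proof}

\section{The homology of the Johnson kernel}

From now on $S$ has no marked point, $g\geq3$, and coefficients are rational. Put $H=H_1(S;\Z)$. By Johnson's theorems \cite{Joh}, the quotient $\I_g/\K_g$ is the lattice $U=\Lambda^3H/H$. The representation $U_\Q=U\otimes\Q$ of the algebraic symplectic group is irreducible.

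Set $\ov G=\MCG_g/\K_g$, an extension of $\Sp$ by $U$. Let $R=\Q[U]$, with augmentation ideal $\mm$. We study the $\ov G$-modules
\[ M_j=H_j(\K_g;\Q)=H_j(\I_g;R), \]
which are in particular $R$-modules.

\subsection{The generic character}

Let $F$ be the fraction field of $R$. The group $\I_g$ acts on $F$ through the tautological character $\chi:\I_g\to U\subset F^\times$.

\begin{lem}\label{lem:generic}
If $g\geq3j+2$, then $M_j\otimes_RF=H_j(\I_g;F)=0$.
\end{lem}

\begin{proof}
Remove a disc from $S$. By a subsurface we mean a connected subsurface $\Sigma$ of what remains, with one boundary component. Its Torelli group $\I(\Sigma)$ acts on $F$ through $\I_g$. If $\Sigma$ has genus at least $2$, it supports a bounding pair map of genus one, and $\chi$ is nontrivial on such a map. We show by induction on $j$ that $H_j(\I(\Sigma);F)=0$ when $\Sigma$ has genus $h\geq3j+2$. The case $j=0$ follows from the preceding remark.

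Let $j\geq1$. In a subsurface of genus $h'$, the semi-simplicial set of systems of tori tethered to the boundary is $\lfloor(h'-3)/2\rfloor$-connected \cite{HV,RWW}. The stabilizer of a $p$-simplex in the Torelli group is the Torelli group of a subsurface of genus $h'-p-1$.

Take $h'=h$ or $h'=h-1$. Then $h'\geq2j+1$, so this set is $(j-1)$-connected. Also $h'-p-1\geq3(j-p)+2$ for $p\geq1$. By induction, the terms $E^1_{p,j-p}$ with $p\geq1$ vanish in the spectral sequence of the action. Hence $H_j$ is spanned by the images of the homology of the vertex stabilizers.

Applying this twice, $H_j(\I(\Sigma);F)$ is spanned by the images of groups $H_j(\I(\Sigma');F)$, where $\Sigma'\subset\Sigma$ has genus $h-2$. There is a subsurface of genus $2$ in $\Sigma$ disjoint from $\Sigma'$. It supports an element $\beta\in\I(\Sigma)$ that centralizes $\I(\Sigma')$ and has $\chi(\beta)\neq1$. Inner automorphisms act trivially on homology, so $\chi(\beta)-1$ kills the image of $H_j(\I(\Sigma');F)$. This completes the induction.

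Finally, let $\Sigma$ be the complement of the disc. The kernel of $\I(\Sigma)\to\I_g$ is the fundamental group of the unit tangent bundle of $S$, and $\I_g$ acts trivially on its rational homology. By the Hochschild--Serre spectral sequence, the first nonzero group $H_i(\I_g;F)$ is a quotient of $H_i(\I(\Sigma);F)$. So $i>j$.
\end{proof}

\subsection{Associated primes}

We use two results.
\begin{itemize}
\item For a primitive class $v\in H$, let $\mathcal C_v$ be the complex of curves with homology class $v$. Minahan proved that $\mathcal C_v$ is $(g-3)$-acyclic. The Torelli group acts on it without rotations (see \cite[\S3]{Gai}).
\item Let $\mathfrak p$ be a nonzero ideal of $R$ of infinite codimension. Bergman proved that some subgroup of finite index in its stabilizer in $\mathrm{GL}(U)$ preserves a proper nonzero subspace of $U_\Q$ \cite{Ber}.
\end{itemize}

\begin{lem}\label{lem:ass}
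If $j\leq g-2$, every associated prime of the $R$-module $M_j$ is zero or maximal.
\end{lem}

\begin{proof}
Fix a primitive $v\in H$, and let $t_v\in\Sp$ be its transvection. For a vertex $\gamma$ of $\mathcal C_v$, let $\ov T_\gamma\in\ov G$ be the image of the Dehn twist about $\gamma$. It lifts $t_v$.

If $\gamma$ and $\gamma'$ are adjacent, the two twists commute, so the element $\ov T_\gamma\ov T_{\gamma'}^{\,-1}$ of $U$ is fixed by $t_v$. Since $\mathcal C_v$ is connected, all the $\ov T_\gamma$ lie in one coset $T\cdot U^{t_v}$, where $T$ is any one of them. In particular they commute.

Consider the spectral sequence of the action of $\K_g$ on $\mathcal C_v$:
\[ E^1_{p,q}=\bigoplus_\sigma H_q((\K_g)_\sigma;\Q), \]
where $\sigma$ runs over the orbits of $p$-simplices. Its abutment surjects onto $M_j$ in degree $j\leq g-2$. The elements $\ov T_\gamma$ act on the spectral sequence. If $\gamma$ is a vertex of $\sigma$, the twist about $\gamma$ fixes $\sigma$ and centralizes its stabilizer. So $\ov T_\gamma$ acts trivially on the summand of $\sigma$.

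It follows that every element of $E^1$ is killed by a finite product of operators $\ov T_\gamma-1$. This property passes to subquotients and extensions, so it holds for every $m\in M_j$. Such a product is a polynomial in $T$ with coefficients in $\Q[U^{t_v}]$, whose leading and constant coefficients are units. Therefore
\[ \sum_{n\in\Z}R\,T^nm \]
is a finitely generated $R$-module. Its finitely many associated primes are permuted by $t_v$.

Thus every associated prime $\mathfrak p$ of $M_j$ is fixed by a positive power of every transvection. Each subgroup of finite index in the stabilizer of $\mathfrak p$ also contains such powers. The logarithms of the transvections span the symplectic Lie algebra, so that subgroup acts irreducibly on $U_\Q$. By Bergman's theorem, $\mathfrak p$ is zero or has finite codimension.
\end{proof}

\subsection{The unipotent part}

Suppose that $g\geq3j+2$. By Lemmas~\ref{lem:generic} and~\ref{lem:ass}, all associated primes of $M_j$ are maximal. So $M_j$ is the direct sum of its primary components. We write
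\[ M_j=M_j^u\oplus M_j', \]
where $M_j^u$ consists of the elements killed by a power of $\mm$, and $M'_j$ is the sum of the other components. Both summands are $\ov G$-submodules.

We use Gaifullin's theorem that $H_j(\I_g;\Z)$ is finitely generated for $j\leq g-2$ \cite[Theorem A]{Gai}.

\begin{pro}\label{pro:finite}
If $g\geq3j+2$, then $M_j^u$ is finite-dimensional.
\end{pro}

\begin{proof}
We argue by induction on $j$. Let $W_n$ be the quotient of $M_j^u$ by the submodule of elements killed by $\mm^n$. Then $\varinjlim W_n=0$. Consider the spectral sequences
\[ \Ext^a_{\Q\ov G}(M_b,W_n)\Longrightarrow H^{a+b}(\MCG_g;W_n). \]
The abutments have direct limit zero, because $\MCG_g$ is of type $FP_\infty$.

Let $b<j$. We have $\Ext^*_R(M_b',W_n)=0$, since $W_n$ has an injective resolution by $\mm$-power torsion modules. So $M'_b$ contributes nothing to the spectral sequence. The contribution of $M_b^u$ is $H^a(\ov G;\Hom(M_b^u,W_n))$. Its direct limit is zero, since $M_b^u$ is finite-dimensional and $\ov G$ is of type $FP_\infty$.

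It follows that $\varinjlim\Hom_{\ov G}(M_j,W_n)=0$. In particular the projection $M_j\to W_n$ is zero for large $n$. This means that $\mm^n$ kills $M_j^u$.

Now consider the spectral sequence $H_a(U;M_b)\Rightarrow H_{a+b}(\I_g;\Q)$. The modules $M_b'$ again contribute nothing, so the terms with $b<j$ are finite-dimensional. By Gaifullin's theorem, $H_0(U;M_j)=M_j^u/\mm M_j^u$ is finite-dimensional too. Since $\mm$ is finitely generated and acts nilpotently, $M_j^u$ is finite-dimensional.
\end{proof}

The translation action of $U$ on $U_\Q$ extends to an affine action of $\ov G$, with linear part given by $\Sp$. This is Morita's extension of the Johnson homomorphism \cite{Mo1}. Let $\OO$ be the algebra of polynomial functions on $U_\Q$, with the induced action of $\ov G$.

\begin{cor}\label{cor:O}
If $g\geq3j+2$, then $H^j(\I_g;\OO)$ is finite-dimensional. Restriction to $\K_g$, followed by evaluation at $0$, embeds it in $H^j(\K_g;\Q)$.
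\end{cor}

\begin{proof}
The $R$-module $\OO$ is the $\mm$-power torsion submodule of the injective module $\Hom_\Q(R,\Q)$. As $R$ is noetherian, $\OO$ is injective. Hence
\[ H^j(\I_g;\OO)=\Hom_R(M_j,\OO)=\Hom_\Q(M_j^u,\Q). \]
Under this identification, the map in the statement is the inclusion into $\Hom_\Q(M_j,\Q)$ as a direct summand.
\end{proof}

\section{The secondary classes and the proof of Theorem B}

We recall Morita's construction, using normalized cochains. Let $x_i$ be a cocycle of degree $4i-2$ on $\Sp$, representing the multiple of the Chern character component $\mathrm{ch}_{2i-1}$ of the Hodge bundle that pulls back to $e_{2i-1}$.

An $\Sp$-invariant alternating $n$-form $\omega$ on $U_\Q$ defines a homogeneous cocycle on $\ov G$,
\[ y(\gamma_0,\dots,\gamma_n)=\int_{[\gamma_0\cdot0,\dots,\gamma_n\cdot0]}\omega, \]
where the integral is over an affine simplex. By Kawazumi and Morita \cite{KM}, there is such a cocycle $y_i$ whose pullback to $\MCG_g$ also represents $e_{2i-1}$. Choose a cochain $z_i$ on $\MCG_g$ with
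\[ \delta z_i=x_i-y_i. \]
Both $x_i$ and $y_i$ vanish on $\K_g$. The secondary class $d_i$ is the class of the cocycle $z_i|_{\K_g}$. Our proof applies to every choice of $x_i$, $y_i$ and $z_i$.

\begin{lem}\label{lem:cone}
There is a cochain $\eta_i$ on $\ov G$, with values in $\OO$, such that $\delta\eta_i=y_i$. Its pullback to $\K_g$ is zero.
\end{lem}

\begin{proof}
Let $\omega$ be the form defining $y_i$, of degree $n=4i-2$. For $u\in U_\Q$, put
\[ \eta_i(\gamma_0,\dots,\gamma_{n-1})(u)=\int_{[u,\gamma_0\cdot0,\dots,\gamma_{n-1}\cdot0]}\omega. \]
This is an affine function of $u$, and the formula is equivariant. Stokes' formula gives $\delta\eta_i=y_i$. On $\K_g$ the simplex is degenerate.
\end{proof}

We use Borel's theorem \cite{Bor}, in the range given in \cite{Tsh} (see also \cite[\S2]{KRW}). For every finite-dimensional rational vector space $V$ with an action of $\Sp$, in degrees at most $g-2$,
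\begin{equation}\label{eq:borel}
H^*(\Sp;V)=\Q[x_1,x_2,\dots]\otimes V^{\Sp}.
\end{equation}
Borel's theorem concerns algebraic representations of arithmetic subgroups. It gives \eqref{eq:borel} by transfer, because $V$ is algebraic on a subgroup of finite index \cite{BMS}. For the same reason $V$ is semisimple.

\begin{proof}[Proof of Theorem B]
Let $g\geq3k+2$, so that $k+1\leq g-2$. The cocycles $x_i$ with $4i-3\leq k$ define a simplicial map
\[ B\Sp\longrightarrow X=\prod_iK(\Q,4i-2). \]
Let $P$ be its homotopy fibre, in the following model. A simplex of $P$ is a simplex of $B\Sp$ together with normalized cochains $w_i$ on it such that $\delta w_i=x_i$. Let $E$ be the pullback of $P$ to $B\MCG_g$. We have two fibrations
\[ \prod_iK(\Q,4i-3)\longrightarrow E\longrightarrow B\MCG_g,
\qquad B\I_g\longrightarrow E\longrightarrow P. \]
The $w_i$ are tautological cochains on $E$. They restrict to the fundamental cocycles on the first fibre, and to zero on the second.

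\medskip

We claim that $H^a(P;V)=0$ for $0<a\leq k$ and every finite-dimensional representation $V$ of $\Sp$. It suffices to treat the cases $V=\Q$ and $V^{\Sp}=0$. In the first case, \eqref{eq:borel} says that $B\Sp\to X$ is a rational cohomology isomorphism through degree $k+1$. The claim follows because $X$ is simply connected. In the second case, $H^a(\Sp;V)=0$ for $a\leq k$. The claim then follows from the spectral sequence of the principal fibration $P\to B\Sp$.

By Corollary~\ref{cor:O}, the claim applies to $V=H^b(\I_g;\OO)$ for all $b\leq k$. The spectral sequence of $E\to P$ therefore shows that $H^k(E;\OO)\to H^k(\I_g;\OO)$ is injective. By the same corollary, the composite
\begin{equation}\label{eq:inj}
H^k(E;\OO)\longrightarrow H^k(\I_g;\OO)\longrightarrow H^k(\K_g;\Q)
\end{equation}
is injective.

\medskip

By Lemma~\ref{lem:cone}, the cochain $z_i+\eta_i-w_i$ on $E$ is a cocycle. Let $\theta_i\in H^{4i-3}(E;\OO)$ be its class. Restriction to $\K_g$ and evaluation at $0$ are multiplicative, and they send $\theta_i$ to $d_i$.

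On the fibre $\prod_iK(\Q,4i-3)$ of $E\to B\MCG_g$, the local system $\OO$ is trivial and the cochains $z_i$ and $\eta_i$ vanish. So $\theta_i$ restricts there to $-[w_i]\otimes1$. The rational cohomology of this fibre is the exterior algebra on the classes $[w_i]$. Hence the products $\theta_{i_1}\cdots\theta_{i_s}$ of degree $k$, with $i_1<\dots<i_s$, are linearly independent in $H^k(E;\OO)$.

Their images under the injection \eqref{eq:inj} are the products $d_{i_1}\cdots d_{i_s}$, which are therefore linearly independent. Taking $k=4i-3$ gives the last assertion of the theorem.
\end{proof}

\begin{thebibliography}{RWW}

\bibitem[And]{And} M.~P.~Anderson, \emph{Exactness properties of profinite completion functors}, Topology 13 (1974).

\bibitem[AM]{AM} M.~Artin and B.~Mazur, \emph{Etale homotopy}, Lecture Notes in Math. 100, Springer, 1969.

\bibitem[BMS]{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\geq3)$ and $Sp_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES 33 (1967).

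\bibitem[Ber]{Ber} G.~M.~Bergman, \emph{The logarithmic limit-set of an algebraic variety}, Trans. Amer. Math. Soc. 157 (1971).

\bibitem[Bog]{Bog} M.~Boggi, \emph{The congruence subgroup property for the hyperelliptic modular group: the open surface case}, Hiroshima Math. J. 39 (2009).

\bibitem[Bor]{Bor} A.~Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974); \emph{II}, in Manifolds and Lie groups, Birkh\"auser, 1981.

\bibitem[Bro]{Bro} K.~S.~Brown, \emph{Cohomology of groups}, Springer, 1982.

\bibitem[CEP]{CEP} T.~Church, M.~Ershov and A.~Putman, \emph{On finite generation of the Johnson filtrations}, J. Eur. Math. Soc. 24 (2022).

\bibitem[Del]{Del} P.~Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris 287 (1978).

\bibitem[DP]{DP} A.~Dimca and S.~Papadima, \emph{Arithmetic group symmetry and finiteness properties of Torelli groups}, Ann. of Math. 177 (2013).

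\bibitem[FM]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem[Gai]{Gai} A.~A.~Gaifullin, \emph{Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.

\bibitem[GJZ]{GJZ} F.~Grunewald, A.~Jaikin-Zapirain and P.~Zalesskii, \emph{Cohomological goodness and the profinite completion of Bianchi groups}, Duke Math. J. 144 (2008).

\bibitem[Hae]{Hae} T.~Haettel, \emph{Compactification de Thurston d'espaces de r\'eseaux marqu\'es et de l'espace de Torelli}, arXiv:1104.3417.

\bibitem[Hai]{Hai} R.~Hain, \emph{Completions of mapping class groups and the cycle $C-C^-$}, Contemp. Math. 150 (1993).

\bibitem[HV]{HV} A.~Hatcher and K.~Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. 17 (2017).

\bibitem[Joh]{Joh} D.~Johnson, \emph{The structure of the Torelli group I}, Ann. of Math. 118 (1983); \emph{II} and \emph{III}, Topology 24 (1985).

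\bibitem[KM]{KM} N.~Kawazumi and S.~Morita, \emph{The primary approximation to the cohomology of the moduli space of curves and cocycles for the stable characteristic classes}, Math. Res. Lett. 3 (1996).

\bibitem[KRW]{KRW} A.~Kupers and O.~Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math. Pi 8 (2020).

\bibitem[LS]{LS} P.~Lochak and L.~Schneps, \emph{Open problems in Grothendieck--Teichm\"uller theory}, Proc. Sympos. Pure Math. 74 (2006).

\bibitem[Mes]{Mes} G.~Mess, \emph{The Torelli groups for genus $2$ and $3$ surfaces}, Topology 31 (1992).

\bibitem[MZ]{MZ} A.~Minasyan and P.~Zalesskii, \emph{Virtually compact special hyperbolic groups are conjugacy separable}, Comment. Math. Helv. 91 (2016).

\bibitem[Mo1]{Mo1} S.~Morita, \emph{The extension of Johnson's homomorphism from the Torelli group to the mapping class group}, Invent. Math. 111 (1993).

\bibitem[Mo2]{Mo2} S.~Morita, \emph{Structure of the mapping class groups of surfaces: a survey and a prospect}, Geom. Topol. Monogr. 2 (1999).

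\bibitem[Mo3]{Mo3} S.~Morita, \emph{Cohomological structure of the mapping class group and beyond}, Proc. Sympos. Pure Math. 74 (2006).

\bibitem[RWW]{RWW} O.~Randal-Williams and N.~Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. 318 (2017).

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[Tsh]{Tsh} B.~Tshishiku, \emph{Borel's stable range for the cohomology of arithmetic groups}, J. Lie Theory 29 (2019).

\end{thebibliography}

\end{document}
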